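\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumerate,fullpage}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{claim}[thm]{Claim}
\DeclareMathOperator{\Pf}{Pf}
\DeclareMathOperator{\rank}{rank}
\newcommand{\FF}{\mathbb{F}_2}
\newcommand{\tr}{^{\mathsf T}}
\newcommand{\prism}{\overline{C_6}}
\newcommand{\case}[1]{\medskip\noindent\underline{Case #1}:}

\begin{document}

\title{Recognizing Solid Bricks}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A graph with a perfect matching is {\it Birkhoff--von Neumann} if the nonnegativity and degree constraints suffice to describe its perfect matching polytope. The bricks with this property are the {\it solid} bricks. A result of Balas (1981) places the recognition of these graphs in co-NP, and membership in P, or even in NP, has been an open problem.

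We give a deterministic polynomial-time algorithm that recognizes Birkhoff--von Neumann graphs. Consequently, one may decide in polynomial time whether a matching covered graph is solid, and whether it has the triangular prism as a conformal minor.

We express the property as an identity of degree four between the Tutte matrix and its inverse, in characteristic two. We then prove that all such identities of bounded degree can be tested deterministically. The proof resembles in outline the strategy by which Kothari and Carvalho generated the simple near-bipartite bricks.
\end{abstract}

\tableofcontents

\section{Solid Bricks}

We follow the terminology of Lucchesi and Murty \cite{lm}. A connected graph with at least one edge is {\it matching covered} if every edge belongs to a perfect matching. A cut of such a graph is {\it tight} if every perfect matching has exactly one edge in it. It is {\it separating} if shrinking either shore to a vertex gives a matching covered graph. Tight cuts are separating, and the graph is {\it solid} if all of its separating cuts are tight.

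A {\it brick} is a nonbipartite matching covered graph whose tight cuts are all trivial. The tight cut decomposition associates a list of bricks with each matching covered graph, and this list can be computed in polynomial time; see \cite{lm}.

\subsection{Birkhoff--von Neumann Graphs}

A graph $G$ with a perfect matching is {\it Birkhoff--von Neumann} if the convex hull of its perfect matchings equals
\[
\{x\in\mathbb{R}^{E(G)} : x\ge 0 \text{ and } x(\partial(v))=1 \text{ for each vertex } v\}.
\]
By a {\it bicycle} we mean a pair $\{C_1,C_2\}$ of vertex-disjoint odd cycles. It is {\it conformal} if $G-V(C_1)-V(C_2)$ has a perfect matching. For instance, the two triangles of the prism $\prism$ form a conformal bicycle. The following is a consequence of the work of Balas \cite{balas}; see also \cite{ckwl}.

\begin{thm}\label{thm:balas}
A graph with a perfect matching is Birkhoff--von Neumann if and only if it has no conformal bicycle.
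\end{thm}

Carvalho, Lucchesi and Murty related this property to separating cuts; see \cite{clm04,lm}.

\begin{thm}\label{thm:clm}
A brick is solid if and only if it is Birkhoff--von Neumann. A matching covered graph is solid if and only if all of its bricks are solid.
\end{thm}

A matching covered graph $G$ is {\it $\prism$-free} if it has no subgraph $H$ such that $G-V(H)$ has a perfect matching and $H$ is obtained from $\prism$ by replacing its edges with odd paths. The first two statements below are due to Kothari and Murty \cite{km}, and the third to Lucchesi, Carvalho, Kothari and Murty \cite{lckm}. The graphs named in (ii) are described in \cite{kc}.

\begin{thm}\label{thm:prism}
The following statements hold:
\begin{enumerate}[(i)]
\item a matching covered graph is $\prism$-free if and only if all of its bricks are;
\item a simple planar brick is $\prism$-free if and only if it is an odd wheel, a staircase of order divisible by four, or the Tricorn;
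\item a simple nonplanar brick, other than the Petersen graph, is $\prism$-free if and only if it is solid.
\end{enumerate}
\end{thm}

\subsection{The Recognition Problem}

Theorem~\ref{thm:balas} supplies a short certificate that a graph is not Birkhoff--von Neumann. The existence of an efficient algorithm, or of a short certificate in the other direction, is a well-known unsolved problem of the subject \cite{ckwl,lckm,lm}. The planar case is settled, since the odd wheels are the only simple planar solid bricks \cite{clm06}. Carvalho, Kothari, Wang and Lin \cite{ckwl} settled the case in which any two vertices of the perfect matching polytope are adjacent. Recent papers treat the Pfaffian solid graphs \cite{klls} and the maximum size of solid graphs \cite{zl}. We solve the recognition problem for all graphs.

\begin{thm}\label{thm:main}
{\sc [Recognition Theorem]}
There is a deterministic polynomial-time algorithm which, given a graph, either finds a conformal bicycle or reports that there is none.
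\end{thm}

Theorems \ref{thm:balas}, \ref{thm:clm} and \ref{thm:prism} now yield the following.

\begin{cor}
Each of the following problems is in {\rm P}:
\begin{enumerate}[(i)]
\item deciding whether a graph is Birkhoff--von Neumann;
\item deciding whether a matching covered graph is solid;
\item deciding whether a matching covered graph is $\prism$-free. \qed
\end{enumerate}
\end{cor}

The exponent of our algorithm is an absolute constant obtained by a compactness argument. We do not estimate it, and we make no claim of practical efficiency.

\subsection{Identities of the Tutte Matrix}

From now on, all fields have characteristic two. Thus a matrix is {\it alternating} if it is symmetric and has zero diagonal, and Pfaffians carry no signs.

Let $G$ be a simple graph on $[n]:=\{1,\dots,n\}$, where $n$ is even. Let $x_{uv}$ be an indeterminate if $uv$ is an edge, and zero otherwise. The {\it Tutte matrix} of $G$ is $T(x):=(x_{uv})$. Its Pfaffian is $P(G):=\sum_M x^M$, where $M$ ranges over the perfect matchings and $x^M:=\prod_{e\in M}x_e$. We abbreviate $P(G)$ to $P$ and $P(G-u-v)$ to $P_{uv}$. If $G$ has a perfect matching, then $B(x):=T(x)^{-1}$ is an alternating matrix whose off-diagonal entries are $P_{uv}/P$.

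\begin{thm}\label{thm:formula}
{\sc [Bicycle Formula]}
With the right-hand sum taken over all bicycles of $G$,
\[
\sum_{a<b<c<d}\bigl(x_{ab}x_{cd}P_{bc}P_{ad}+x_{bc}x_{ad}P_{ab}P_{cd}\bigr)
=\sum_{\{C_1,C_2\}}x^{E(C_1\cup C_2)}\,P\bigl(G-V(C_1\cup C_2)\bigr)^2 .
\]
\end{thm}

The right-hand side is nonzero precisely when $G$ has a conformal bicycle. The left-hand side, divided by $P^2$, is a polynomial of degree four in the entries of $T(x)$ and $B(x)$. Most of this paper is devoted to testing such an expression without random choices.

\begin{thm}\label{thm:identity}
{\sc [Identity Theorem]}
For each fixed $k$, the following problem has a deterministic polynomial-time algorithm. Given a simple graph with a perfect matching, and a polynomial $Q$ over $\FF$ of degree at most $k$, decide whether $Q(T(x),B(x))$ is the zero function.
\end{thm}

Cancellation modulo powers of two underlies the randomized algorithms of Bj\"orklund and Husfeldt \cite{bh} and of Hirai and Namba \cite{hn} for disjoint paths. Pant and Singh \cite{ps} recently used identity testing to recognize Pfaffian graphs in randomized polynomial time.

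The deterministic results closest to Theorem~\ref{thm:identity} are those of Cunningham and Geelen \cite{cg}, who treat a single minor of the Tutte matrix, and of Chatterjee, Ghosh, Gurjar and Raj \cite{cggr}, who compare two determinants in which every variable has a coefficient matrix of rank one. We use the first of these. Our algorithm finds a point near which a nonzero function can be detected by changing only a few coordinates. This way of testing identities is due to Shpilka and Volkovich \cite{sv} and to Agrawal, Saha and Saxena \cite{ass}.

\subsection{Thin Edges and Thin Lines}

Building on the work of Norine and Thomas \cite{nt} and of Carvalho, Lucchesi and Murty \cite{clm06}, Kothari and Carvalho \cite{kc} proved a generation theorem for simple near-bipartite bricks. They admit only reductions that stay within the class, and they locate thin edges by means of an integer potential. Wherever the reduction fails, one local pattern repeats and produces a ladder or a partial biwheel, which they handle directly.

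Our proof has a similar outline, although we use none of their theorems. Our objects are submatrices of $B$, in which an edge is represented by a pair of indices called a line. A line is thin if deleting it leaves the same algebraic relations as giving it a generic weight. A minimal witness to the failure of an identity has no thin line. We use an integer potential to find a thin line in every sufficiently regular family, with one exception. As in a ladder, each segment of the exceptional family meets the rest in essentially bounded dimension, and we handle this family directly.

\medskip
\noindent{\bf Organization of this paper:}

\smallskip
\noindent
Section~\ref{sec:systems} introduces systems and chains, states our two theorems about chains, and sketches the main proof. These two theorems are proved in Sections~\ref{sec:thin} and~\ref{sec:critical}. Section~\ref{sec:main} contains the proofs of Theorems \ref{thm:identity}, \ref{thm:formula} and \ref{thm:main}.

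\section{Systems and Chains}\label{sec:systems}

\subsection{Systems}

A {\it system} is an alternating matrix $M$ over a field, whose indices consist of a finite set $O$ of {\it terminals} and of two indices $(g,1)$ and $(g,2)$ for each member $g$ of a linearly ordered set of {\it lines}. The number of lines is finite unless we say otherwise.

We identify a set of lines with the set of their indices. We write $M[I,J]$ for the block with rows $I$ and columns $J$, and $v_I$ for the part of a vector $v$ on $I$. The notation $I<J$ means that every line of $I$ precedes every line of $J$. For a set $S$ of lines, $M|S$ is the principal submatrix on $O\cup S$. {\it Deleting} a set $U$ of lines gives the system $M-U$.

Let $\Omega:=\left(\begin{smallmatrix}0&1\\1&0\end{smallmatrix}\right)$. Suppose that each line $g$ is given a weight $y_g$, which is either zero or a new indeterminate. Let $Y$ be the block diagonal matrix that equals $y_g\Omega$ on each line $g$ and vanishes on the terminals. We define
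\[
M(y):=M(1+YM)^{-1}=M+MYM+MYMYM+\cdots .
\]
When nothing else is said, all the $y_g$ are indeterminates. Direct calculation shows that $M(y)$ is alternating, and that
\begin{equation}\label{eq:flow}
M(y)(y')=M(y+y'),\qquad (1+MY)^{-1}=1+M(y)Y .
\end{equation}
If $y$ vanishes outside $S$, then $M(y)|S=(M|S)(y)$.

To {\it eliminate} a set $U$ of lines is to form the system $M/U:=M(y)-U$, where $y$ is indeterminate on $U$ and zero elsewhere. By (\ref{eq:flow}), lines may be eliminated one at a time and in any order.

We say that $M$ is {\it saturated} if $\rank M[I,J]=\rank M(y)[I,J]$ for all disjoint sets $I$ and $J$ of lines. In that case, the rank is also the same when only some of the $y_g$ are set to zero.

Let $R$ be a polynomial over $\FF$ in the entries of an $O\times O$ matrix. We say that $M$ is {\it $R$-critical} if the function
\[
f_M(y):=R\bigl(M(y)[O,O]\bigr)
\]
is nonzero, but becomes zero whenever any one $y_g$ is set to zero. Elimination preserves both saturation and $R$-criticality.

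As an example, take terminals $o,o'$ and lines $1,\dots,n$. Put ones in the positions $\{o,(1,1)\}$, $\{(n,2),o'\}$ and $\{(g,2),(g+1,1)\}$ for $g<n$, and zeros elsewhere. Then $M(y)[o,o']=y_1\cdots y_n$, so critical systems may be arbitrarily long. However, this system is not saturated when $n\ge3$, because $M[1,3]=0$ whereas $M(y)[1,3]\ne0$.

\subsection{Types and Thin Lines}

The {\it type} of a finite tuple $u$ of field elements is the prime ideal of all polynomials over $\FF$ that vanish at $u$. Every prime ideal is the type of some tuple. We denote by $\dim u$ the transcendence degree of $\FF(u)$. A tuple $u'$ is a {\it specialization} of $u$ if its type contains that of $u$. A vector $\Delta$ is {\it tangent} to $u$ if $\sum_i(\partial_iQ)(u)\Delta_i=0$ for every $Q$ in the type of $u$. We need two standard facts.
\begin{itemize}
\item If $u'$ is a specialization of $u$, then $\dim u'\le\dim u$, with equality only if their types coincide.
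\item The tangent vectors to $u$, over any field containing $u$, form a space of dimension $\dim u$. Indeed, they correspond to the derivations of $\FF(u)$, and $\FF$ is perfect.
\end{itemize}

We regard a system as the tuple of its entries, and we compare systems by matching their lines in order. For any polynomial $Q$ over $\FF$, the equation $Q(M(y))=0$ amounts to finitely many polynomial equations in $M$: clear the denominator $\det(1+YM)$ and take coefficients in $y$. Hence the type of $M$ determines that of $M/U$. It also determines whether $M$ is saturated, and whether $f_M=0$. Setting $y=0$ shows that $M-U$ is a specialization of $M/U$.

A line $g$ of $M$ is {\it thin} if $M-g$ and $M/g$ have the same type. If $M$ is $R$-critical then $f_{M-g}=0$, whereas $f_{M/g}=f_M\neq0$. This proves the following.

\begin{prop}\label{prop:nothin}
An $R$-critical system has no thin line. \qed
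\end{prop}

\subsection{Chains and their Limits}

A {\it chain} is a sequence $M_0,M_1,\dots$ of saturated systems with the same terminals, such that $M_n$ has line set $[n]$ and $M_n/g$ has the type of $M_{n-1}$ for every $g\in[n]$.

The {\it gaps} of a set $S\subseteq[n]$ are the sizes of the $|S|+1$ possibly empty intervals into which $S$ divides $[n]-S$.

\begin{prop}\label{prop:limit}
For every chain there is a system $F$, with line set $\mathbb{Q}$, such that the type of $F|S$ depends only on $|S|$ for finite $S$. These types, called the {\em limit types}, have the following properties:
\begin{enumerate}[(i)]
\item $M_n|S$ has limit type if all gaps of $S$ are large enough in terms of $|S|$;
\item for every $S\subseteq [n]$, a system of limit type with $|S|$ lines is a specialization of $M_n|S$;
\item if $M$ has limit type, then so has $M/U$.
\end{enumerate}
\end{prop}

\begin{proof}
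Let $S\subseteq[n]$ and $S'\subseteq[n']$ have the same size $m$, and suppose that each gap of $S'$ is at least the corresponding gap of $S$. Eliminating the surplus lines in the gaps of $S'$ gives a system with the type of $M_n$. Deleting these lines instead, we see that $M_{n'}|S'$ is a specialization of $M_n|S$. Thus the types grow with the gaps. By the Hilbert basis theorem, they are equal to a single ideal $\mathfrak q_m$ once all gaps are large.

Subsets of a set with large gaps also have large gaps, so the ideals $\mathfrak q_m$ are compatible with restriction. Place a copy of $\mathfrak q_m$ on each $m$-subset of $\mathbb{Q}$. The union of these copies is a prime ideal, and we let $F$ consist of the residues of the variables modulo this ideal. This proves (i) and (ii).

Finally, let $S$ and $U$ be disjoint, and let $S\cup U$ have large gaps. Then $(M_n|(S\cup U))/U=(M_n/U)|S$, and $S$ has large gaps in $[n]-U$. This proves (iii).
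\end{proof}

\subsection{Slopes and Narrow Chains}\label{sec:slopes}

Fix a chain. If $I<J$, then by saturation $M_n[I,J]$ keeps its rank when all other lines are eliminated. This rank is therefore a function $\rho(|I|,|J|)$, independent of $n$. The same function gives the rank of $F[I,J]$.

We shall often use the following consequence of submodularity. If the rank of a submatrix depends only on the number of lines that supply its rows, then it is a concave function of that number. In particular, it increases strictly until it reaches its final value. The same holds for columns.

It follows that $\rho(i,j)$ reaches its final value $\rho(i,\infty)$ by $j=2i$. The function $\rho(i,\infty)$ is concave in $i$, and we let $r\in\{0,1,2\}$ denote its eventual increment. Likewise, $r'$ denotes the eventual increment of $\rho(\infty,j)$. We call $r$ and $r'$ the {\it slopes} of the chain. Reversing the order of the lines interchanges them. Each of them is zero precisely when $\rho$ is bounded. If $r=2$, then $\rho(i,\infty)=2i$ for all $i$.

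Suppose now that $r=1$. Then there is an integer $a\ge0$ such that $\rho(i,\infty)=\min(2i,a+i)$. Let $M$ have either limit type or the type of a member of the chain, and fix a set $A$ of $a$ lines. A line is {\it admissible} if it follows $A$ and is followed by at least $2a+4$ lines.

\begin{lem}\label{lem:vectors}
In this situation, the following statements hold.
\begin{enumerate}[(i)]
\item For each admissible $g$ there is a nonzero vector $v^g$, unique up to a scalar, which is supported on $A\cup\{g\}$ and such that $Mv^g$ vanishes on all lines after $g$. Its part $\mu_g:=(v^g)_g$ is nonzero.
\item Let $I$ be a set of admissible lines, and let $J>I$ have at least $2a+2|I|$ lines. Every vector $v$ supported on $A\cup I$ with $(Mv)_J=0$ is a combination of the $v^g$, $g\in I$.
\item Put $\xi_g:=\mu_g\tr(Mv^g)_g$. If $g\ne h$ are admissible, then $\mu_g\tr(Mv^h)_g=0$. If moreover $\xi_g\ne0$, then $(Mv^h)_g=0$.
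\end{enumerate}
\end{lem}

\begin{proof}
Statement (i) holds because $\rho(a,\infty)=2a$ and $\rho(a+1,\infty)=2a+1$. The vectors in (ii) form a space of dimension $2(a+|I|)-(2a+|I|)=|I|$, and the $v^g$ are independent. This proves (ii).

In (iii) we may assume that $g<h$. Let $y$ be indeterminate on $g$ alone. By (i) applied to $M/g$, there is a vector $\tilde v$ supported on $A\cup\{h\}$, with $\tilde v_h\ne0$, such that $M(y)\tilde v$ vanishes on the lines after $h$. Put $v:=(1+YM)^{-1}\tilde v$. Then $Mv=M(y)\tilde v$, and $v=\tilde v+YMv$ is supported on $A\cup\{g,h\}$. By (ii), we may scale so that $v=\lambda v^g+v^h$.

Put $w:=(Mv^g)_g$ and $w':=(Mv^h)_g$. The equation $\tilde v_g=0$ reads
\[
\lambda(\mu_g+y_g\Omega w)=y_g\Omega w' .
\]
Hence $\det(\mu_g+y_g\Omega w,\ \Omega w')=0$. As $y_g$ is an indeterminate, both $\det(\mu_g,\Omega w')$ and $\det(\Omega w,\Omega w')$ vanish. The first of these equals $\mu_g\tr w'$. If $\xi_g\neq0$, then $\mu_g$ and $\Omega w$ are independent, whence $w'=0$.
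\end{proof}

If $r'=1$, we define $a'$, $A'$, $v'^g$ and $\mu'_g$ in the same way, with the order reversed. A chain is {\it narrow} if it satisfies the following conditions:
\begin{enumerate}[(i)]
\item $r=r'=1$,
\item in $F$, the vectors $\mu_g$ and $\mu'_g$ are parallel, and
\item in $F$, we have $\xi_g=0$.
\end{enumerate}
The last two conditions are decided by the type of the restriction to $A\cup\{g\}\cup A'$ and a fixed number of further lines on either side of $g$. They are therefore independent of the choice of $A<g<A'$ in $\mathbb{Q}$.

\subsection{The Thin Line and Narrow Chain Theorems}

The first theorem below is proved in Section~\ref{sec:thin}. The two statements that follow it are proved in Section~\ref{sec:critical}.

\begin{thm}\label{thm:thin}
{\sc [Thin Line Theorem]}
If a chain is not narrow, then one of its members has a thin line.
\end{thm}

\begin{thm}\label{thm:narrow}
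{\sc [Narrow Chain Theorem]}
For each $R$, a narrow chain has only finitely many $R$-critical members.
\end{thm}

\begin{prop}\label{prop:extract}
If there are saturated $R$-critical systems with arbitrarily many lines, then there is a chain all of whose members are $R$-critical.
\end{prop}

Together with Proposition~\ref{prop:nothin}, these results have the following consequence.

\begin{cor}\label{cor:bounded}
For each $R$ there is an integer $N(R)$ such that every saturated $R$-critical system has fewer than $N(R)$ lines. \qed
\end{cor}

\subsection{Proof Sketch of Theorem~\ref{thm:main}}

By the Bicycle Formula, it suffices to test an identity of bounded degree. We do this in three stages.

We first find a point at which every small nonzero minor of $B(x)$ is nonzero. At this point all small systems arising from $G$ are saturated. By Corollary~\ref{cor:bounded}, a fixed polynomial in boundedly many entries of $B(x)$ can then be tested by changing boundedly many coordinates.

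This allows us to find a second point, which is generic for a suitable finite list of such polynomials. Finally, a dimension count shows that boundedly many changes to the second point suffice to test an identity of bounded degree, even if it involves all entries of $T(x)$ and $B(x)$.

\section{Thin Lines}\label{sec:thin}

Throughout this section, we fix a chain $(M_n)$ with limit $F$. We write $d_m$ for $\dim(F|S)$, where $|S|=m$.

\subsection{Freedom}

For a finite set $S\subset\mathbb{Q}$ and lines $g<h$ in $S$, consider the transcendence degree of the block $F[g,h]$ over the entries of $F|S$ outside this block and its transpose. The least value $\alpha$ that occurs in this way is the {\it freedom} of the chain.

\begin{lem}\label{lem:growth}
$\alpha\binom m2\le d_m\le\alpha\binom m2+O(m^{3/2})$.
\end{lem}

\begin{proof}
For the lower bound, adjoin the blocks one at a time.

For the upper bound, suppose that $\alpha$ is attained on a set of $m_0$ lines. Among $m$ lines, mark every $\lceil\sqrt m\,\rceil$-th one. First adjoin the diagonal blocks, the terminal rows and the rows of the marked lines. These have $O(m^{3/2})$ entries. All but $O(m^{3/2})$ pairs $g<h$ are unmarked and have at least $m_0$ marked lines before, between and after them. Each such pair extends, using marked lines, to a copy of the configuration that attains $\alpha$. Its block therefore contributes at most $\alpha$.
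\end{proof}

The definition of $\alpha$ concerns lines that are far apart in $M_n$. The next lemma finds a thin line whenever the same bound holds for lines that are close together.

\begin{lem}\label{lem:potential}
Let $c$ be a constant, and let $O^+$ consist of the terminals and the first and last $c$ lines of $M_n$. Suppose that, whenever $c<g<h\le n-c$, the block $M_n[g,h]$ has transcendence degree at most $\alpha$ over the entries of
\[
M_n[O^+,O^+\cup\{g,h\}],\qquad M_n[g,g]\qquad\text{and}\qquad M_n[h,h].
\]
Then some member of the chain has a thin line.
\end{lem}

\begin{proof}
Declare all indices in $O^+$ to be terminals. The systems $M_{n+2c}$ then form a new chain, whose thin lines are thin in the old chain. Removing the new terminals from its limit gives the old limit types. By Lemma~\ref{lem:growth}, its freedom is therefore at least $\alpha$. So we may assume that $c=0$.

For any system $M$, put $b:=M[O,O]$ and $u_g:=(M[O,g],M[g,g])$. In $F$, the transcendence degree of $u_{j+1}$ over $(b,u_1,\dots,u_j)$ is nonincreasing in $j$, since the type of $F|S$ depends only on $|S|$. Let $s$ be its final value, attained at $j=j_0$. Adjoining first the $u_g$ and then the blocks, we obtain $d_n\ge sn+\alpha\binom n2$. By Proposition~\ref{prop:limit}(ii), the potential
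\[
\phi(n):=\dim M_n-sn-\alpha\tbinom n2
\]
is a nonnegative integer.

Let $n$ be large. Choose $j_0+1$ lines of $M_{n+1}$ with large gaps, and let $g$ be the last of them. By Proposition~\ref{prop:limit}(i), the tuple $u_g$ has transcendence degree at most $s$ over $M_{n+1}-g$. By hypothesis, each of the $n$ blocks joining $g$ to another line adds at most $\alpha$. Thus
\[
\dim M_{n+1}\le\dim(M_{n+1}-g)+s+\alpha n .
\]
If $g$ is not thin, then $\dim(M_{n+1}-g)<\dim(M_{n+1}/g)=\dim M_n$, and so $\phi(n+1)<\phi(n)$. This cannot hold for all large $n$.
\end{proof}

\subsection{Varying One Block}

Fix an integer $t_0\ge1$ such that $t_0\ge 2a+4$ if $r=1$, such that $t_0\ge2a'+4$ if $r'=1$, and such that $\rho(t_0,t_0)$ is the maximum of $\rho$ if $r=0$.

For $t\ge t_0$, consider systems $M$ whose lines are $S^-<g<h<S^+$, where $|S^-|=|S^+|=t$. Put $S:=S^-\cup S^+$. When they are needed, $A$ consists of the first $a$ lines of $S^-$, and $A'$ of the last $a'$ lines of $S^+$. Let $\mathcal E_t$ be the following set of polynomials in the entries of $M$:
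\begin{itemize}
\item for each $Q$ in the limit type on $2t$ lines, the coefficients in $y_g,y_h$ of the polynomial $\det(1+YM)^{\deg Q}\,Q(M/\{g,h\})$;
\item for all $I<J$, the minors of $M[I,J]$ of order $\rho(|I|,|J|)+1$.
\end{itemize}
They all vanish when $M$ has limit type.

For a $2\times2$ matrix $\varepsilon$, let $\Delta_\varepsilon$ be the alternating matrix with $\Delta_\varepsilon[g,h]=\Omega\varepsilon\Omega$ that vanishes outside this block and its transpose. Let $\mathcal V(M)$ be the space of those $\varepsilon$ for which every member of $\mathcal E_t$ has derivative zero at $M$ in the direction $\Delta_\varepsilon$. For systems of limit type, $\dim\mathcal V(M)$ depends only on $t$. We let $\nu$ denote its least value over all $t\ge t_0$.

\begin{lem}\label{lem:nu}
If $\nu\le\alpha$, then some member of the chain has a thin line.
\end{lem}

\begin{proof}
Let $t$ attain $\nu$. Choose $c$ so large that $S^-$ and $S^+$ can be placed among the first and last $c$ lines of $M_n$, respectively, with gaps that satisfy Proposition~\ref{prop:limit}(i) even after two further lines are removed. Let $c<g<h\le n-c$, and put $M:=M_n|(S\cup\{g,h\})$. Then $M/\{g,h\}=(M_n/\{g,h\})|S$ has limit type. Hence all of $\mathcal E_t$ vanishes at $M$.

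Let $L:=\FF(M)$, and let $L_0$ be generated by the entries outside $M[g,h]$ and its transpose. An $L_0$-derivation of $L$ is determined by its value $\Omega\varepsilon\Omega$ on $M[g,h]$. Applying it to the equations in $\mathcal E_t$ shows that $\varepsilon\in\mathcal V(M)$. The transcendence degree of $L$ over $L_0$ is at most the dimension of the space of these derivations, and hence at most $\dim\mathcal V(M)$.

The linear equations that define $\mathcal V(M)$ have coefficients polynomial in $M$, so its dimension cannot decrease under specialization. By Proposition~\ref{prop:limit}(ii), $\dim\mathcal V(M)\le\nu\le\alpha$. Lemma~\ref{lem:potential} now applies.
\end{proof}

In order to compare $\nu$ with $\alpha$, we turn members of $\mathcal V(M)$ into tangent vectors.

\begin{lem}\label{lem:tangent}
Let $M$ have limit type, and let $\varepsilon\in\mathcal V(M)$. Put $\tilde M:=M(y)$, where $y$ is indeterminate on $\{g,h\}$ and zero elsewhere. The following statements hold:
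\begin{enumerate}[(i)]
\item the sum of $\tilde M[S,g]\,\varepsilon\,\tilde M[h,S]$ and its transpose is tangent to $\tilde M[S,S]$;
\item the same is true with $M$ in place of $\tilde M$;
\item if $r=0$, then $\varepsilon=0$;
\item if $r=1$, then the columns of $\varepsilon$ are multiples of $\mu_g$; if $r'=1$, then its rows are multiples of $(\mu'_h)\tr$.
\end{enumerate}
\end{lem}

\begin{proof}
By (\ref{eq:flow}), the derivative of $M(y)$ in the direction $\Delta_\varepsilon$ is
\[
(1+MY)^{-1}\Delta_\varepsilon(1+YM)^{-1}=(1+\tilde MY)\,\Delta_\varepsilon\,(1+Y\tilde M).
\]
Its $S\times S$ block is $y_gy_h$ times the matrix in (i). Let $Q$ belong to the type of $\tilde M[S,S]$. By Proposition~\ref{prop:limit}(iii), it belongs to the limit type. Since $Q(\tilde M[S,S])=0$, the factor $\det(1+YM)^{\deg Q}$ merely multiplies its derivative. The first family in $\mathcal E_t$ therefore gives (i). The matrices $M[S,S]$ and $\tilde M[S,S]$ have the same type, so setting $y=0$ in (i) gives (ii).

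Suppose that $r=0$. Border a largest nonsingular submatrix of $M[S^-,S^+]$ with one row of $g$ and one column of $h$. The resulting minor lies in $\mathcal E_t$, and its derivative is a nonzero multiple of the corresponding entry of $\Omega\varepsilon\Omega$. This proves (iii).

Suppose that $r=1$. Take the rows $A\cup\{g\}$, with $2a+1$ independent columns from $S^+$ and one column of $h$. This minor lies in $\mathcal E_t$. The cofactors of the column of $h$ form a nonzero multiple of $v^g$. Hence $\mu_g\tr\Omega\varepsilon=0$, which is the first assertion of (iv). The second is symmetric.
\end{proof}

\subsection{Proof of the Thin Line Theorem}

Suppose that the chain is not narrow. By Lemma~\ref{lem:nu}, it suffices to prove that $\nu\le\alpha$. We may assume that $\nu\ge1$, whence both slopes are positive by Lemma~\ref{lem:tangent}(iii). By symmetry, we may also assume that $r\le r'$.

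We work in $F$, with finite sets of lines $S^-<I<S^+$, where $|I|=m$ and $|S^-|=|S^+|=t$. We apply Lemma~\ref{lem:tangent} to all pairs $g<h$ in $I$. For column vectors $u$ and $u'$, write $u\wedge u':=u(u')\tr+u'u\tr$. The tangent vector given by Lemma~\ref{lem:tangent}(ii) is then
\[
\sum_{i,j}\varepsilon_{ij}\,F[S,(g,i)]\wedge F[S,(h,j)] .
\]
Its restriction to any $S'\subseteq S$ is tangent to $F[S',S']$. The wedge products of distinct pairs from an independent set are independent. Consequently,
\begin{equation}\label{eq:transfer}
\text{if $F[S',I]$ has independent columns for some $S'\subseteq S$, then } d_{|S'|}\ge\nu\tbinom m2 .
\end{equation}
Note also that $\alpha$ is an integer. By Lemma~\ref{lem:growth}, a bound $d_j\ge\binom m2$ with $j=O(m)$, valid for all large $m$, thus implies that $\alpha\ge1$.

\case{1} $r=r'=2$.

\smallskip\noindent
We claim that $\rho(m,m+1)=2m$. This is trivial for $m=0$. If it holds for $m$, then $\rho(m,m+1)<\rho(\infty,m+1)$, and concavity gives $\rho(m+1,m+1)\ge2m+1$. Since $\rho(m+1,\infty)=2m+2$, concavity in the other argument gives $\rho(m+1,m+2)=2m+2$.

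Now apply (\ref{eq:transfer}) with $t=m+1$ and $S'=S^+$. We obtain $d_{m+1}\ge\nu\binom m2$ for all large $m$, and Lemma~\ref{lem:growth} gives $\alpha\ge\nu$.

\case{2} $r=1$ and $r'=2$.

\smallskip\noindent
By Lemma~\ref{lem:tangent}(iv), $\nu\le2$. Applying (\ref{eq:transfer}) with $t=2m$ and $S'=S^-$ shows that $\alpha\ge1$. So suppose that $\nu=2$. Then, for every $t$, the space $\mathcal V$ consists of all matrices whose columns are multiples of $\mu_g$.

Let $I=I_1\cup I_2$, where $I_1<I_2$, $|I_1|=t$ and $|I_2|=4t$. Let $U_1$ be spanned by the vectors $F[S,g]\mu_g$ for $g\in I_1$, and let $U_2$ be the column space of $F[S,I_2]$. All of $U_1\wedge U_2$ is tangent to $F[S,S]$. We estimate its dimension.

The rank of $F[S,J]$, for $S^-<J<S^+$, is concave in $|J|$ and at most $4t$. It has therefore reached its final value at $J=I_2$, and so $U_1\subseteq U_2$.

Next, restrict the $t$ vectors $F[\,\cdot\,,g]\mu_g$, $g\in I_1$, to $j$ lines between $A$ and $I_1$. Their rank is a concave function of $j$, and it reaches $t$ because $r'=2$. Taking the lines of $S^--A$, we get $t-a\le\dim U_1\le t$.

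The projection of $U_1$ to $S^+$ lies in the column space of $F[S^+,A]$, and so has dimension at most $2a$. The projection of $U_2$ to $S^+$ has dimension $\rho(4t,t)=2t$. Hence $\dim U_2\ge3t-3a$, and
\[
d_{2t}\ \ge\ \binom{\dim U_1}{2}+\dim U_1\,(\dim U_2-\dim U_1)\ \ge\ \tfrac52t^2-O(t).
\]
By Lemma~\ref{lem:growth}, $2\alpha\ge\frac52$. Thus $\alpha\ge2$.

\case{3} $r=r'=1$, and $\mu_g$ is not parallel to $\mu'_g$.

\smallskip\noindent
By Lemma~\ref{lem:tangent}(iv), $\nu=1$. Take $t=2m+t_0$. Suppose that $v$ is supported on $I$ and that $(Fv)_S=0$. By Lemma~\ref{lem:vectors}(ii) and its mirror image, each $v_g$ is a multiple of both $\mu_g$ and $\mu'_g$. Hence $v=0$. By (\ref{eq:transfer}), $d_{2t}\ge\binom m2$, and so $\alpha\ge1$.

\case{4} $r=r'=1$, and $\mu_g$ is parallel to $\mu'_g$.

\smallskip\noindent
Again $\nu=1$. In every system of limit type, $\mathcal V$ is spanned by $\mu_g\mu_h\tr$. Since the chain is not narrow, $\xi_g\ne0$. Take $t=2m+t_0$, and put $M:=F|(S\cup I)$. Let $\tilde M:=M(y)$, where $y$ is indeterminate on all of $I$ and zero on $S$. For $g\in I$, put $w_g:=\tilde M[S,g]\mu_g$.

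Fix $g<h$ in $I$. By Lemma~\ref{lem:vectors}(iii), both $Mv^g$ and $Mv^h$ vanish on $I-\{g,h\}$. These products are therefore unchanged when $I-\{g,h\}$ is eliminated. The resulting system thus has the same vectors $\mu_g$ and $\mu_h$, and it has limit type. Applying Lemma~\ref{lem:tangent}(i) to it, and using (\ref{eq:flow}), we find that $w_g\wedge w_h$ is tangent to $\tilde M[S,S]$.

We now show that the $w_g$ are independent. Let $\tilde v$ be supported on $I$, with each $\tilde v_g$ a multiple of $\mu_g$, and suppose that $(\tilde M\tilde v)_S=0$. The vector $v:=(1+YM)^{-1}\tilde v$ is supported on $I$, and $Mv=\tilde M\tilde v$. By Lemma~\ref{lem:vectors}(ii), $v=\sum_g\lambda_gv^g$. By Lemma~\ref{lem:vectors}(iii),
\[
\tilde v_g=\lambda_g\bigl(\mu_g+y_g\Omega(Mv^g)_g\bigr).
\]
Multiplying on the left by $\mu_g\tr\Omega$ gives $0=\lambda_gy_g\xi_g$. Thus every $\lambda_g$ vanishes, and $\tilde v=0$.

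Since $\tilde M|S$ has limit type, we conclude that $d_{2t}\ge\binom m2$, and so $\alpha\ge1$. This completes the proof of Theorem~\ref{thm:thin}. \qed

\section{Properties of Critical Systems}\label{sec:critical}

\subsection{Proof of Proposition~\ref{prop:extract}}

We use the standard Ramsey argument for extracting an indiscernible sequence. For a set $Z$ of lines, let $M^Z$ be obtained from $M$ by eliminating all lines outside $Z$. Enumerate all pairs $(n_i,Q_i)$, where $Q_i$ is a polynomial over $\FF$ in the entries of a system with $n_i$ lines.

Given $j$, take a very large saturated $R$-critical system $M$. For each $i\le j$, colour each set $Z$ of $n_i$ lines according to whether $Q_i(M^Z)=0$. By Ramsey's theorem, some set of $j$ lines is homogeneous for all these colourings. Eliminate the other lines, and call the result $L_j$. It is saturated and $R$-critical.

Pass to a subsequence of the $L_j$ along which, for each $i$, the $i$-th colour is eventually constant. For each $n$, the polynomials that eventually vanish at the systems $L_j^Z$ with $|Z|=n$ form a prime ideal. Let $M_n$ be a system of this type.

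Saturation, $R$-criticality, and each equation $Q(M/g)=0$ are Boolean combinations of finitely many polynomial equations in $M$. Each of them therefore holds for $M_n$ if and only if it eventually holds for $L_j^Z$. It follows that $M_n$ is saturated and $R$-critical. Since $L_j^Z/g=L_j^{Z-g}$, it also follows that $M_n/g$ has the type of $M_{n-1}$. \qed

\subsection{Proof of the Narrow Chain Theorem}

Fix a narrow chain and a polynomial $R$ of degree at most $k$, where $k\ge1$. In this proof, `bounded' means bounded independently of $n$. Suppose that $n$ is large and that $M:=M_n$ is $R$-critical.

Place $A$, $A'$ and the further lines mentioned at the end of Section~\ref{sec:slopes} near the two ends of $[n]$, with large gaps. By Proposition~\ref{prop:limit}(i), there is a bounded $c$ such that every line $g$ in $I:=\{c+1,\dots,n-c\}$ is admissible on both sides and satisfies $\xi_g=0$ and, after scaling, $\mu'_g=\mu_g$.

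A change of basis of determinant one on a line preserves $\Omega$, and hence leaves $M(y)[O,O]$ unchanged. So we may assume that $\mu_g$ is the first basis vector of $g$, for each $g\in I$. Write $M=M^0+D$, where $D$ consists of the entries between the second indices of distinct lines of $I$.

\begin{claim}\label{claim:interface}
There is a space of bounded dimension, with a vector $\sigma(U)$ for each set $U\subseteq I$ of lines, such that $\sigma(\emptyset)\ne0$ and the following holds. For each interval $C\subseteq I$ and each set $X$ of indices outside $C$, some linear function takes $\sigma(U)$ to $\Pf M^0[U\cup X]$ for all $U\subseteq C$.
\end{claim}

Here and below, $\Pf M[X]$ denotes the Pfaffian of the principal submatrix on $X$.

\begin{proof}
Let $g<h$ lie in $I$. The equations $(Mv^g)_h=0$ and $(Mv'^h)_g=0$ give
\[
M^0[(g,1),h]=(v^g_A)\tr M[A,h],\qquad M^0[(g,2),(h,1)]=M[(g,2),A']\,v'^h_{A'} ,
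\]
and $M^0[(g,2),(h,2)]=0$. Hence each index $i$ of $I$ has vectors $p_i$ and $q_i$, of bounded length, such that $M^0[i,j]=p_i\tr q_j$ whenever the line of $i$ precedes that of $j$. Let $\pi_i$ consist of $p_i$, of $q_i$, and of the boundedly many entries of row $i$ outside $I$. For each index $j$ outside $C$, one linear function takes $\pi_i$ to $M^0[i,j]$ for all $i$ in $C$.

Put $\sigma(U):=\sum_W\Pf M^0[U-W]\bigwedge_{i\in W}\pi_i$, in the exterior algebra, where $W$ ranges over the sets of indices of $U$. Sorting pairings by the indices that are paired between $U$ and $X$, we have
\[
\Pf M^0[U\cup X]=\sum_{\substack{W\subseteq U,\ W'\subseteq X\\ |W|=|W'|}}\Pf M^0[U-W]\,\det M^0[W,W']\,\Pf M^0[X-W'] .
\]
For fixed $W'$, the determinant is a linear function of $\bigwedge_{i\in W}\pi_i$. The claim follows.
\end{proof}

For $X\subseteq O$, put $\Pi_X:=\sum_Uy^U\Pf M[X\cup U]$, where $U$ ranges over all sets of lines. The matrix $M(y)[O,O]$ is the Schur complement onto $O$ of the matrix obtained from $M$ by adding $y_g^{-1}\Omega$ on each line $g$. Its off-diagonal entries are therefore $\Pi_{\{o,o'\}}/\Pi_\emptyset$. Thus
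\[
\hat f:=\Pi_\emptyset^{\,k}\,f_M
\]
is a linear combination of products of $k$ polynomials $\Pi_X$. As $M$ is $R$-critical, $\hat f$ is nonzero, and each of its monomials involves every variable.

\begin{claim}\label{claim:few}
There is a bounded $\kappa$ such that each $\Pi_X$ is a linear combination of polynomials
\[
\Pi_{X,W}:=\sum_{U\supseteq W}y^U\Pf M^0[(X\cup U)-W],
\]
where $W$ is a set of at most $\kappa$ second indices of lines of $I$.
\end{claim}

\begin{proof}
We have $\Pf M[X\cup U]=\sum_W\Pf D[W]\,\Pf M^0[(X\cup U)-W]$, where $W$ ranges over the sets of second indices in $U\cap I$. It remains to bound $|W|$ in a nonzero term.

By Lemma~\ref{lem:vectors}(iii), and since $\xi_g=0$, we have $\mu_g\tr(Mv^h)_g=0$ for all $g,h\in I$. That is, $M[(g,1),(h,1)]=M[(g,1),A]\,v^h_A$. Hence the principal submatrix on the first indices of $I$ has rank at most $2a$.

Let $U$ have $u$ lines in $I$, and let $X\cup U$ have $b$ indices outside $I$. The submatrix of $M^0$ on $(X\cup U)-W$ has order $b+2u-|W|$, and rank at most $2a+2(b+u-|W|)$. If it is nonsingular, then $|W|\le2a+b\le 2a+|O|+4c$.
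\end{proof}

Thus $\hat f$ is a linear combination of products of $k$ polynomials $\Pi_{X,W}$. We say that such a product {\it marks} the lines that meet its sets $W$. It marks at most $k\kappa$ lines. The rest of the proof adapts the argument of Agrawal, Gurjar, Korwar and Saxena \cite{agks} for products of invertible matrices.

For an exponent vector $e$ supported on $I$, put
\[
\tau(e):=\sum\sigma(U_1)\otimes\dots\otimes\sigma(U_k),
\]
where the sum is over all $U_1,\dots,U_k$ with $y^{U_1}\cdots y^{U_k}=y^e$. These vectors lie in a space of bounded dimension $w$, and $\tau(0)\neq0$.

For an interval $C\subseteq I$ and a vector $e$ supported on $C$, let $[e]_C$ extract the coefficient of $y^e$, with the variables outside $C$ regarded as constants. Consider a product that marks no line of $C$. By Claim~\ref{claim:interface}, its image under $[e]_C$ is a linear function of $\tau(e)$, and this function does not depend on $e$.

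Now fix a monomial $y^e$ of $\hat f$, and let $e_C$ be the vector that agrees with $e$ on $C$ and vanishes elsewhere. Any $w$ consecutive lines of $I$ have $w+1$ initial segments. Hence they have a nonempty initial segment $C$ such that
\[
\tau(e_C)=\sum_{C'}\lambda_{C'}\,\tau(e_{C'}),
\]
where $C'$ ranges over the proper initial segments of $C$. The operator
\[
\Lambda_C:=[e_C]_C+\sum_{C'}\lambda_{C'}[e_{C'}]_C
\]
annihilates every product that marks no line of $C$.

As $n$ is large, we may choose $k\kappa+1$ disjoint intervals of this kind. Their operators commute, and every product leaves one of the intervals unmarked. So the composition of the operators annihilates $\hat f$.

On the other hand, every monomial of $\hat f$ involves every variable, and so the terms with $C'\ne C$ contribute nothing. Applied to $\hat f$, the composition thus agrees with that of the operators $[e_C]_C$. The result is nonzero, because $y^e$ occurs in $\hat f$. This contradiction completes the proof of Theorem~\ref{thm:narrow}. \qed

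\section{Recognition Theorem}\label{sec:main}

\subsection{Proof of the Identity Theorem}

Fix $k\ge1$, and let $G=(V,E)$ be a simple graph on $n$ vertices that has a perfect matching. We compute in a finite field $K$ of characteristic two. Its size is a sufficiently large polynomial in $n$, and so it can be constructed by exhaustive search.

If $f$ is a polynomial of bounded degree $j$ in the entries of $T(x)$ and $B(x)$, then $P^{j+1}f$ is a polynomial in $x$ of degree $O(n)$. A {\it witness} for $f$ is a point $p\in K^E$ with $P(p)\ne0$ and $f(p)\neq0$. A point $p$ with $P(p)\ne0$ is {\it generic} for a list of such functions if it is a witness for each nonzero function on the list.

Witnesses can be merged. Suppose that we have $\ell$ polynomials of degree at most $d$, and a point at which each is nonzero. Interpolate a polynomial curve of degree less than $\ell$ through these $\ell$ points. The product of the polynomials restricts to a nonzero polynomial of degree less than $d\ell^2$ on the curve. As $|K|>d\ell^2$, trying all values of the parameter gives a point at which none of them vanishes.

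\begin{claim}\label{claim:minors}
For fixed $j$, a point that is generic for all minors of $B(x)$ of order at most $j$ can be found in polynomial time.
\end{claim}

\begin{proof}
By Jacobi's identity, each minor of $B(x)$ equals $\det T(x)[X,X']/P^2$ for some $X,X'\subseteq V$ of equal size. A {\it perfect path-matching} of $G[X\cup X']$ consists of $|X-X'|$ vertex-disjoint paths from $X-X'$ to $X'-X$, together with a perfect matching of the remaining vertices. Cunningham and Geelen \cite{cg} proved that one can find a perfect path-matching, or decide that there is none, in deterministic polynomial time.

A term of $\det T(x)[X,X']$ corresponds to such a family of paths, together with directed cycles that cover the remaining vertices. The terms that contain a cycle of length at least three cancel in pairs, by reversing a cycle. The other terms correspond to the perfect path-matchings. If there is none, the determinant is zero. Otherwise, it equals one at the incidence vector of any perfect path-matching, since the edges of one contain no other. Merge these points, including one for $X=X'=V$.
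\end{proof}

We next attach systems to $G$. Let $p$ be a point, over any field, with $P(p)\neq0$. Let $O$ be a list of vertices, possibly with repetitions, and let $Z$ be an ordered set of edges. Let $\Gamma$ be the matrix, with rows indexed by $V$, that has one unit column for each member of $O$ and one for each end of each edge in $Z$. Then $M:=\Gamma\tr B(p)\Gamma$ is a system with terminals $O$ and lines $Z$. For $y$ supported on $Z$, we have $T(p+y)=T(p)+\Gamma Y\Gamma\tr$. Expanding the inverse gives
\begin{align}
M(y)&=\Gamma\tr B(p+y)\,\Gamma,\label{eq:graph1}\\
B(p+y)&=B(p)+B(p)\,\Gamma\,\bigl(Y+YM(y)Y\bigr)\,\Gamma\tr B(p).\label{eq:graph2}
\end{align}

We say that $Z$ {\it detects} $f$ at $p$ if $f(p+y)\ne0$, where $y$ is indeterminate on $Z$ and zero elsewhere. If $f\neq0$, then $E$ detects $f$. If $p\in K^E$ and a set $Z$ of bounded size detects $f$, then $f$ has a witness that agrees with $p$ outside $Z$, because $|K|$ exceeds the degree of $P^{j+1}f$. Exhaustive search over all such sets and points takes polynomial time.

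\begin{claim}\label{claim:fixed}
Let $\mathcal R$ be a fixed finite set of polynomials over $\FF$ in the entries of a matrix of fixed order. In polynomial time, one can find a point that is generic for all functions $R(B(x)[O,O])$, where $R\in\mathcal R$ and $O$ is a list of vertices.
\end{claim}

\begin{proof}
Let $N$ be the largest of the numbers $N(R)$ in Corollary~\ref{cor:bounded}. By Claim~\ref{claim:minors}, we can find a point $p$ that is generic for the minors of $B(x)$ of order at most $2N$. Suppose that $f:=R(B(x)[O,O])$ is nonzero, and let $Z$ be a minimal set that detects $f$ at $p$. By (\ref{eq:graph1}), the corresponding system is $R$-critical.

Suppose that $|Z|\ge N$. Eliminate all but $N$ lines, to obtain an $R$-critical system $M'$. Both $M'[I,J]$ and $M'(y)[I,J]$ are submatrices of $B$, with the same at most $2N$ rows and columns, evaluated at points obtained from $p$ by adding indeterminates. Their ranks lie between the rank at $p$ and the rank at $x$, and these two ranks are equal by the choice of $p$. So $M'$ is saturated, contrary to Corollary~\ref{cor:bounded}.

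Hence $|Z|<N$. Exhaustive search therefore finds a witness for every nonzero function on our list, and we merge these witnesses with $p$.
\end{proof}

It remains to pass from boundedly many entries of $B(x)$ to all of them. Fix $s$ such that $(4s^2+s+1)^{3k}<2^s$. For a system $M$ with $s$ lines and no terminals, let $\mathcal W(M)$ be spanned, over the field of $M$, by the products of at most $3k$ factors taken from the variables $y_g$ and the entries of $M(y)$. Its dimension is less than $2^s$. We call $M$ {\it special} if $\mathcal W(M)$ contains a nonzero function that vanishes whenever any one $y_g$ is set to zero.

Multiply the spanning products by $\det(1+YM)^{3k}$. Write their coefficients as the columns of a matrix $\Phi$, whose rows are indexed by the monomials in $y$. The entries of $\Phi$ are fixed polynomials in $M$. Observe that $M$ is special if and only if the rank of $\Phi$ drops when we remove the rows of the monomials that involve every variable. Let $\mathcal R$ be the set of all minors of $\Phi$. Then the set of members of $\mathcal R$ that vanish at $M$ decides whether $M$ is special.

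The proof of the next claim is the leading diagonal argument of Forbes, Shpilka, Tzameret and Wigderson \cite{fstw}.

\begin{claim}\label{claim:special}
If $y'$ consists of new indeterminates, then $M(y')$ is not special.
\end{claim}

\begin{proof}
Suppose that it is, and put $z:=y'+y$. By (\ref{eq:flow}), each member of $\mathcal W(M(y'))$ has the form $\sum_ic_i(y')w_i(z)$, where the $w_i$ form a basis of $\mathcal W(M)$. Clearing denominators, we obtain a nonzero polynomial $u(z,y')$ that is divisible by $\prod_g(z_g+y'_g)$. Its coefficient matrix, with rows indexed by monomials in $z$ and columns by monomials in $y'$, has rank less than $2^s$.

For each $g$ in turn, replace $u$ by its homogeneous part of highest degree in $(z_g,y'_g)$. This preserves divisibility. It does not raise the rank, since it amounts to scaling both variables by an indeterminate and taking the leading coefficient. In the end, each row and each column of the matrix has at most one nonzero entry. So $u$ has fewer than $2^s$ monomials, and these stay distinct when we put $y'=(1,\dots,1)$.

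However, a nonzero multiple of $\prod_{g=1}^s(z_g+1)$ has at least $2^s$ monomials. Indeed, as a polynomial in $z_s$ it has at least two nonzero coefficients, and induction applies to each of them. This is a contradiction.
\end{proof}

We now apply Claim~\ref{claim:fixed} to $\mathcal R$, with lists of $2s$ vertices, and we let $p$ be the resulting point. Put $f:=Q(T(x),B(x))$.

\begin{claim}\label{claim:detect}
If $f\neq0$, then some set of fewer than $s$ edges detects $f$ at $p$.
\end{claim}

\begin{proof}
Let $Z$ be a minimal detecting set, and suppose that it has a subset $S$ of size $s$. Let $p'$ be obtained from $p$ by adding indeterminates on $Z-S$. Let $M$ be the system at $p'$ with lines $S$ and no terminals. For $y$ indeterminate on $S$, the function $f(p'+y)$ lies in $\mathcal W(M)$, by (\ref{eq:graph2}). The minimality of $Z$ shows that $M$ is special.

Let $O$ list the ends of the edges in $S$, and let $R\in\mathcal R$. If $R(B(x)[O,O])$ is zero, then $R$ vanishes at both $M$ and $M(y')$, by (\ref{eq:graph1}). Otherwise, this function is nonzero at $p$, and so $R$ vanishes at neither. Hence $M(y')$ is special as well, contrary to Claim~\ref{claim:special}.
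\end{proof}

Thus $f\neq0$ if and only if $f$ has a witness that differs from $p$ in fewer than $s$ coordinates. This completes the proof of Theorem~\ref{thm:identity}. \qed

\subsection{Proof of the Bicycle Formula}

Place the vertices in order on a circle, and draw the edges as chords. The left-hand side has one term for each unordered pair $\{e,f\}$ of disjoint edges that do not cross. If $e=ab$ and $f=cd$, with $a,b,c,d$ in cyclic order, this term is $x_ex_fP_{bc}P_{ad}$.

Each monomial of this term arises from a perfect matching $M_1$ of $G-b-c$ and a perfect matching $M_2$ of $G-a-d$. The multiset $H:=e+f+M_1+M_2$ has degree two at every vertex. It therefore consists of doubled edges and of cycles of length at least three. We fix such an $H$ and compute the coefficient of $x^H$.

For a given pair $\{e,f\}$, we must count the ways of splitting $H-e-f$ into matchings $M_1$ and $M_2$, with $a,d$ covered by $M_1$ and $b,c$ covered by $M_2$. If a cycle of $H$ avoids both $e$ and $f$, this number is even, possibly zero. If $e$ lies in a doubled edge, or in an even cycle that avoids $f$, then $a$ and $b$ are the ends of an odd path of $H-e-f$, and the number is zero. The same applies to $f$. Only two cases remain.

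\case{1} $H$ has exactly two cycles $C_1$ and $C_2$, both odd, and each contains one of $e$ and $f$.

\smallskip\noindent
Every such noncrossing pair has exactly one splitting. Each edge of $C_1$ is crossed by an even number of edges of $C_2$, and $|C_1||C_2|$ is odd. Hence the number of noncrossing pairs is odd, and the coefficient is one.

\case{2} $H$ has exactly one cycle $C$, and it contains both $e$ and $f$.

\smallskip\noindent
As $n$ is even, so is $C$. Colour its vertices alternately black and white. If the paths of $C-e-f$ join $b$ to $c$ and $a$ to $d$, a splitting exists precisely when both paths are odd. If they join $a$ to $c$ and $b$ to $d$, it exists precisely when both are even. In either event, a splitting exists if and only if $a$ and $c$ have the same colour, and it is then unique.

We are thus counting the pairs of disjoint edges $uv$ and $u'v'$ of $C$, with $u$ and $u'$ black, for which the chord $uu'$ crosses the chord $vv'$. Fix $\{u,u'\}$, and suppose that $u$ has $i$ neighbours in $C$ on one side of $uu'$ and that $u'$ has $i'$ neighbours on that side. The number of choices for $v$ and $v'$ is $i(2-i')+(2-i)i'$, which is even. Hence the coefficient is zero.

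\medskip
The left-hand side is therefore the sum of $x^H$ over all $H$ that consist of a bicycle and a doubled perfect matching of the remaining vertices. In characteristic two, this is the right-hand side. \qed

\subsection{Proof of Theorem~\ref{thm:main}}

We may assume that $G$ is simple and has even order. We first show how to decide whether $G$ has a conformal bicycle.

Suppose that $G$ has a perfect matching. By Theorem~\ref{thm:formula}, it has a conformal bicycle if and only if
\[
\sum_{a<b<c<d}\bigl(T_{ab}B_{bc}T_{cd}B_{da}+B_{ab}T_{bc}B_{cd}T_{da}\bigr)\neq0 .
\]
We decide this by Theorem~\ref{thm:identity}, with $k=4$.

For the remaining graphs, a standard augmenting path argument suffices. By a {\it cover} we mean a spanning subgraph whose components are single edges and odd cycles.

\begin{claim}
Suppose that $G$ has no perfect matching. Then $G$ has a conformal bicycle if and only if it has both a cover and a matching that misses exactly two vertices.
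\end{claim}

\begin{proof}
Necessity is clear. For sufficiency, choose a cover with the least number $j$ of odd cycles. This number is even and positive. Suppose that $j\ge4$. The single edges of the cover, together with a maximum matching of each cycle, form a matching $M$ that misses one vertex of each cycle. It is not maximum, and so it has an augmenting path.

This path has a subpath that joins two distinct cycles and has no internal vertex on any of the cycles. No edge of $M$ leaves a cycle, so the first and last edges of the subpath are not in $M$. The subpath and the two cycles together therefore have a perfect matching. This gives a cover with $j-2$ odd cycles, a contradiction. Thus $j=2$.
\end{proof}

A cover exists if and only if the bipartite double cover of $G$ has a perfect matching. Both conditions of the claim can thus be tested by a maximum matching algorithm.

Finally, suppose that $G$ has a conformal bicycle. Consider the edges in turn, and delete each one whose deletion leaves a graph with a conformal bicycle. The final graph consists of a bicycle and a perfect matching of the other vertices, and we return this bicycle. This completes the proof of the Recognition Theorem. \qed

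\end{document}
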